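# Cliques in Paley graphs of prime order: beyond the Hanson–Petridis bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Paley graph of prime order $p$ has clique number less than $0.67\sqrt p$ for all large $p$. The best previous bound was $(0.7071\ldots+o(1))\sqrt p$, due to Hanson and Petridis. More strongly, every set of at least $0.67\sqrt p$ vertices has edge density bounded away from $0$ and $1$. The proof studies the cross-ratios of a clique, using an incidence bound for Möbius transformations and a positivity argument in Katz's convolution category of $\ell$-adic sheaves.

## 1. Introduction

Let $p\equiv1\pmod 4$ be prime, and let $\chi$ be the quadratic character of $\mathbb F_p$. The Paley graph $P_p$ has vertex set $\mathbb F_p$, with $a,b$ adjacent when $\chi(a-b)=1$. Its clique number $\omega(P_p)$ is the standard test case for bounds on cliques and regular induced subgraphs of strongly regular graphs.

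**Previous results.** The Delsarte–Hoffman bound gives $\omega(P_p)\le\sqrt p$. Greaves and Soicher [6] sharpened this bound for strongly regular graphs, and Evans [5] similarly sharpened Haemers' bound on the order of a $d$-regular induced subgraph. For $P_p$ and $d=O(\sqrt p)$, the bounds of Haemers and Evans are both $\sqrt p+2d+O(1)$.

Hanson and Petridis [7] proved
$$\omega(P_p)\le \tfrac12\big(\sqrt{2p-1}+1\big),$$
and Di Benedetto, Solymosi and White [4] gave another proof. The refinements of Kalmynin [8] and of Cochrane, Yip and Yoo [2] treat equality and near equality, and leave the constant $1/\sqrt2$ unchanged. Smaller constants were known only under conjectures about localizations of $P_p$; see Kunisky [10] and [1, Entry 12].

**New results.**

**Theorem 1.** *There are absolute constants $\delta>0$ and $p_0$ with the following property. If $p\ge p_0$ is a prime with $p\equiv 1\pmod 4$, then every $A\subseteq\mathbb F_p$ with $|A|\ge0.67\sqrt p$ induces a subgraph of $P_p$ of edge density between $\delta$ and $1-\delta$. In particular,*
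$$\omega(P_p)<0.67\sqrt p .$$

The theorem immediately improves the bounds of Haemers and Evans for $P_p$ by a constant factor.

**Corollary 2.** *For large $p$ and every $d\le\delta\sqrt p/2$, each induced subgraph of $P_p$ of average degree $d$ has fewer than $0.67\sqrt p$ vertices.*

Both statements fail for Paley graphs of square order, because of subfields. We do not compute $\delta$ or $p_0$, and we do not obtain $\omega(P_p)=o(\sqrt p)$.

**Outline.** Suppose $A$ is nearly a clique and $|A|\sim c\sqrt p$. Let $\mu$ be the distribution of its cross-ratios.

1. The density of $\mu$ is bounded in $L^2$ (§§2–3). This is the only step that needs $p$ to be prime.
2. The correlations of $\mu$ with trace functions are then the Fourier coefficients of an almost nonnegative function $f$ on a coset of a compact group. Local monodromy supplies a group element $\sigma$ that plays the role of graph complementation. Pairing $f$ with its translate by $\sigma$ gives $2c^2+(\text{a sum of squares})\le 1$ (§§4–5). This already recovers the constant $1/\sqrt2$.
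3. A clique biases the Frobenius traces of the Legendre family of elliptic curves. This keeps the sum of squares away from zero (§6).

Step 2 is modelled on the clique–coclique bound of Delsarte and Lovász. Its positivity input is the one in the localized linear program of Magsino, Mixon and Parshall [12]. The use of ratios of differences for such problems goes back to Shkredov [15].

## 2. Rich Möbius transformations

For $A\subseteq\mathbb F_p$ and $g\in\mathrm{PGL}_2(\mathbb F_p)$, let $k(g)=|\{a\in A:g(a)\in A\}|$. Write $(k)_j=k(k-1)\cdots(k-j+1)$.

**Proposition 3.** *If $n=|A|\le\sqrt p$, then $\sum_g (k(g))_4=O(n^6)$.*

We show that
$$|\{g\text{ not affine}:k(g)\ge k\}|=O(n^6/k^5)\qquad(3\le k\le n).\tag{1}$$
Dyadic summation then bounds the contribution of the non-affine maps. The affine maps contribute at most $n^2\sum_{g\text{ affine}}(k(g))_2\le n^6$.

Over $\mathbb C$, the bound (1) is due to Solymosi and Tardos [16]. Over $\mathbb F_p$, the Szemerédi–Trotter theorem of Lewko [11] and Miao–Xie [13], with the pinning argument used in [17, 18], gives $n^6/k^4$. That would lose a logarithm in Proposition 3, which we cannot afford. We instead adapt the idea in [11, 13] of interpolating with extra variables that record derivatives.

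*Proof of (1).* Put $N=n^2\le p$. Three points determine a Möbius map, so we may assume $k\ge200$. Work over $\mathbb F=\overline{\mathbb F}_p$. The graph of a non-affine map is a hyperbola $(x-a)(y-b)=e$ with $e\neq0$. Call it *rich* if it contains at least $k$ points of $A\times A$. Set
$$s=\lceil300N/k^2\rceil,\qquad D=\lceil3\sqrt{Ns}\,\rceil .$$
Then $s\le301N/k^2$, $D\le70N/k$, $2D<p$ and $ks/2>2D$.

*Interpolation.* There is a nonzero $\Phi\in\mathbb F[x,y,a,b]$, of degree at most $D$ in each of $x,y$ and total degree at most $s$ in $(a,b)$, such that for every $(x_0,y_0)\in A\times A$,
$$\Phi\Big(x_0+(x_0-a)\tau,\ y_0-(y_0-b)\frac{\tau}{1+\tau},\ a,\ b\Big)\equiv0\pmod{\tau^s}\tag{2}$$
in $\mathbb F[a,b][[\tau]]$. Indeed, the coefficient of $\tau^j$ has degree at most $s+j$ in $(a,b)$. So there are at most $3Ns^3$ linear conditions on more than $D^2s^2/2$ unknowns. The substitution in (2) parametrizes the hyperbola with centre $(a,b)$ through $(x_0,y_0)$.

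*Removing invariant factors.* Put $\xi=x-a$, $\eta=y-b$, $e=\xi\eta$ and $X=\xi\partial_x-\eta\partial_y$. A polynomial of degree at most $D$ in each of $x,y$ has a unique expression
$$\sum_{i=0}^D\xi^iG_i(a,b,e)+\sum_{i=1}^D\eta^iG_{-i}(a,b,e).\tag{3}$$
The term containing $G_i$ has $X$-eigenvalue $i$. These eigenvalues are distinct because $2D<p$. Since $X$ does not increase total degree, an irreducible factor $f$ of $\Phi$ with $f\mid Xf$ is an eigenvector. Up to a scalar it is therefore $\xi$, $\eta$, or a polynomial in $a,b,e$.

Write $\Phi=G\Phi_1$, where $G$ collects the irreducible factors lying in $\mathbb F[a,b,e]$. Under the substitution in (2), $G$ becomes independent of $\tau$. Hence $\Phi_1$ satisfies (2) unless $e-(x_0-a)(y_0-b)$ divides $G$. As a polynomial in $x,y,a,b$, each such factor has degree one in $(a,b)$. So at most $s$ points $(x_0,y_0)$ are exceptional. Discard the at most $s^3$ hyperbolas containing at least $k/2$ exceptional points.

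On a remaining rich hyperbola, $\Phi_1$ restricts to a Laurent polynomial in $\xi$ with exponents in $[-D,D]$. It has at least $ks/2>2D$ zeros with multiplicity, so it vanishes identically.

Let $H$ be the product of the distinct irreducible factors $f$ of $\Phi$ with $f\nmid Xf$. Then $H$ and $XH$ are coprime, and $H$ vanishes on every remaining rich hyperbola. Expand $H$ as in (3), and let $Z\subset\mathbb A^3$ be the common zero set of the $G_i$. The remaining rich hyperbolas give points $(a,b,e)\in Z$. Also $\dim Z\le1$, because a common factor of the $G_i$ would divide both $H$ and $XH$.

*Counting.* Regard $H$ and $XH$ as coprime elements of $\mathbb F(x)[y,a,b]$. Each remaining rich hyperbola gives a distinct point $(b+e/(x-a),a,b)$ at which all $X^jH$ vanish.

Let $Y$ run over the irreducible curves in $\{H=XH=0\}$ that contain such a point, and let $m_Y$ be the intersection multiplicity along $Y$. In $\mathbb P^1\times\mathbb P^2$, let $u_Y$ and $v_Y$ be the degrees of $Y$ against the hyperplane classes of the first and second factors. Bézout's theorem gives
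$$\sum_Ym_Yu_Y\le(s+1)^2,\qquad\sum_Ym_Yv_Y\le2D(s+1).\tag{4}$$

Suppose first that some $X^jH$ does not vanish on $Y$. Then this happens for some $j\le m_Y+1$. To see this, consider the ideals $I_j=(H,XH,\dots,X^jH)$ in the local ring of $\mathbb A^3$ at the generic point of $Y$. The ideal $I_1$ has colength $m_Y$, and $I_j=I_{j+1}$ implies that $I_j$ contains every $X^iH$.

The polynomial $X^jH$ has degree at most $D$ in $y$ and at most $s+j$ in $(a,b)$. Thus $Y$ contains at most $Du_Y+(s+m_Y+1)v_Y$ of our points. By (4), these curves account for $O(Ds^2)$ hyperbolas.

Now suppose that all $X^jH$ vanish on $Y$. Then each term of (3) vanishes on $Y$, since the eigenvalues are distinct. As $\xi\eta$ is not identically zero on $Y$, every $G_i$ vanishes on $Y$. Hence, in the coordinates $(a,b,e)$, the curve $Y$ agrees generically with an irreducible curve $C\subseteq Z$ defined over $\mathbb F$.

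The rational map
$$C\times\mathbb A^1\dashrightarrow\mathbb A^2,\qquad(a,b,e,x)\mapsto\big(x,\ b+e/(x-a)\big)$$
is dominant of degree $u_Y$. Its target is normal, so its finite fibres have at most $u_Y$ points. Thus a point of $A\times A$ lies on at most $u_Y$ hyperbolas from $C$, or on all of them. The latter holds for at most two points. So $C$ contains at most $u_YN/(k-2)$ rich hyperbolas. By (4), these curves account for $O(s^2N/k)$ hyperbolas.

The total is $O(s^3+Ds^2+s^2N/k)=O(N^3/k^5)$. ∎

## 3. The cross-ratio measure

Suppose Theorem 1 is false, and put $c=0.67$. Multiplication by a non-residue complements $P_p$. By averaging, we can pass to a subset of prescribed size without lowering the edge density. So there is a sequence of primes $p\to\infty$ with sets $A\subset\mathbb F_p$ of size $n=\lceil c\sqrt p\,\rceil$ and edge density $1-o(1)$. All asymptotic notation refers to this sequence.

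Choose distinct $a_1,a_2,a_3,a_4\in A$ uniformly at random, and put $h(z)=(z-a_1)/(z-a_2)$. Let $\mu$ be the distribution of the cross-ratio $\lambda=h(a_3)/h(a_4)\in\mathbb F_p\setminus\{0,1\}$. Write $\mu(t)=\sum_\lambda\mu(\lambda)t(\lambda)$ for a function $t$, and set
$$L(\lambda)=p^{-1/2}\sum_{x\in\mathbb F_p}\chi\big(x(x-1)(x-\lambda)\big).$$

**Lemma 4.**

(a) *The measure $\mu$ is invariant under the six Möbius maps permuting $\{0,1,\infty\}$. It gives mass $1-o(1)$ to $\{\lambda:\chi(\lambda)=\chi(1-\lambda)=1\}$.*

(b) *We have $p\sum_\lambda\mu(\lambda)^2\le B$ for an absolute constant $B$.*

(c) *For every character $\psi$ of $\mathbb F_p^\times$, the number $\nu(\psi)=1+(n-3)\mu(\psi)$ lies in $[0,n]$.*

(d) *We have $\mu(L)\ge c-o(1)$.*

*Proof.* (a) Permuting the $a_i$ gives the invariance. With probability $1-o(1)$ the $a_i$ form a clique. Both $\lambda$ and $1-\lambda$ are ratios of products of differences of the $a_i$.

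(b) Two quadruples have the same cross-ratio exactly when a Möbius map, necessarily unique, takes one to the other. So $\sum\mu(\lambda)^2=\sum_g(k(g))_4/(n)_4^2=O(n^{-2})$ by Proposition 3.

(c) The number $\nu(\psi)$ is the average over $a_1\neq a_2$ of
$$\frac1{n-2}\Big|\sum_{z\in A\setminus\{a_1,a_2\}}\psi(h(z))\Big|^2 .$$

(d) If the $a_i$ form a clique, the substitution $x=h(z)/h(a_4)$ gives
$$\sqrt p\,L(\lambda)=\sum_z\prod_{i=1}^4\chi(z-a_i)+O(1).$$
For the other quadruples, both sides are $O(\sqrt p)$ by Weil's bound. Put $S(z)=\sum_{a\in A}\chi(z-a)$. Quadruples with a repeated entry contribute $O(n^2p+n^3\sqrt p)$ to $\sum_zS(z)^4$. Therefore
$$\mu(L)=\frac{1}{n^4\sqrt p}\sum_zS(z)^4+o(1).$$
The terms with $z\in A$ already contribute $(1-o(1))n^5$ to this sum. ∎

## 4. Sheaves and convolution

Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. "Geometric" means over $\overline{\mathbb F}_p$. Call a lisse sheaf $\pi$ on $\mathbb P^1_{\mathbb F_p}\setminus\{0,1,\infty\}$ *admissible* if:

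- it is pure of weight $0$ and geometrically irreducible;
- its local monodromy at $0,1,\infty$ is tame, with all eigenvalues $\pm1$;
- it is not geometrically isomorphic to the constant sheaf or to $\mathcal L_{\chi(\lambda)}$.

An example is $U=\mathcal L_{\chi(1-\lambda)}$. Geometrically, the only other admissible sheaf of rank one is $\mathcal L_{\chi(\lambda(1-\lambda))}$.

The *type* of $\pi$ at one of the three points is $(r_+,b_+;r_-,b_-)$. Here $r_\pm$ is the dimension of the generalized $\pm1$-eigenspace of the local monodromy, and $b_\pm$ is its number of Jordan blocks. The rank is $r=r_++r_-$.

Extend $\pi$ across $1$ by direct image, and let $t_\pi$ be its trace function on $\mathbb F_p^\times$. Then $|t_\pi|\le r$. Put
$$T_\pi(\psi)=p^{-1/2}\sum_{\lambda\ne0}t_\pi(\lambda)\psi(\lambda).$$

### 4.1 Results quoted from the literature

**(F1)** (Deligne [3].) For admissible sheaves of bounded rank, $T_\pi(\psi)=O(1)$ for every $\psi$. The average $p^{-1}\sum t_\pi\overline{t_{\pi'}}$ is $1+O(p^{-1/2})$ if $\pi=\pi'$. It is $O(p^{-1/2})$ if $\pi$ and $\pi'$ are not geometrically isomorphic.

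**(F2)** (Katz [9, Chapters 2–6].) Shift $\pi$ by $[1]$ and twist it by $(-p^{-1/2})^{\deg}$. This gives a perverse sheaf on $\mathbb G_m$ with trace function $t_\pi/\sqrt p$, which we also call $\pi$.

Under middle convolution $*$, finitely many such objects generate a semisimple neutral Tannakian category, all of whose objects are pure of weight $0$. Its unit $\mathbf 1$ is the skyscraper sheaf at $1$. The dual $\pi^\vee$ is the pullback of the contragredient under inversion, so $t_{\pi^\vee}(\lambda)=\overline{t_\pi(1/\lambda)}$. The Tannakian dimension is $\dim\pi=r-b_+$, computed from the type at $1$.

The Tannakian group $G$ is reductive. The geometric category gives a closed normal subgroup $G_0$, and extension of scalars corresponds to restriction to $G_0$. Fix a maximal compact subgroup $K$ of $G$, and write $\operatorname{tr}_M$ for the character of an object $M$. For each $\psi\ne1,\chi$ there is $\theta_\psi\in K$ such that
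$$\operatorname{tr}_M(\theta_\psi)=\sum_{\lambda\ne0}\psi(\lambda)\operatorname{tr}(\mathrm{Frob}_\lambda\mid M)\qquad\text{for all }M.$$
In particular $\operatorname{tr}_\pi(\theta_\psi)=T_\pi(\psi)$.

**(F3)** (Rojas-León [14, main theorems].) For a geometrically semisimple object $M$, let $V_z(M)$ be the inertia representation on its vanishing cycles at $z\in\overline{\mathbb F}_p^\times$. For a middle extension this is the generic stalk modulo the inertia invariants. For a skyscraper sheaf it is the stalk.

If $M$ and $M'$ are tame at $0$ and $\infty$, then so is $M*M'$, and
$$V_z(M*M')\cong\bigoplus_{uv=z}\rho_{u,v}\big(V_u(M),V_v(M')\big).$$
The functors $\rho_{u,v}$ are bi-exact and do not depend on $M,M'$.

**(F4)** (Katz [9, Chapter 16]; Rojas-León [14, Proposition 6.1].) For a pure object $M$ and a Kummer character $\eta$, put
$$W_\eta(M)=\sum_{e}T^{e}+\sum_{e'}T^{-e'}+\text{constant}.$$
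Here $e$ and $e'$ run over the sizes of the Jordan blocks with character $\eta$ at $0$ and at $\infty$ respectively. The constant makes the value at $T=1$ equal to $\dim M$. Then
$$W_\eta(M*M')=W_\eta(M)\,W_\eta(M').$$
We write $W_+$ and $W_-$ for the cases $\eta=1$ and $\eta=\chi$.

### 4.2 The signed dimension

Work in the category generated by a finite set of admissible sheaves. Define $\operatorname{sd}M$ to be the number of trivial composition factors of $V_1(M)$ minus the number of quadratic ones.

**Lemma 5.** *Every geometrically irreducible object is geometrically trivial or admissible. All composition factors of $V_1(M)$ are trivial or quadratic, and*
$$\operatorname{sd}(M*M')=\operatorname{sd}M\cdot\operatorname{sd}M',\qquad|\operatorname{sd}M|\le\dim M.$$
*The statements about $V_1$ and $\operatorname{sd}$ also hold in the geometric category.*

*Proof.* By (F3), all objects are lisse on $\mathbb G_m\setminus\{1\}$ and tame at $0$ and $\infty$. By (F4), $W_\eta$ is constant for $\eta\neq1,\chi$. So only the eigenvalues $\pm1$ occur at $0$ and $\infty$.

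Apply (F3) to $\mathbf 1*\mathbf 1=\mathbf 1$, to $\mathbf 1*U=U*\mathbf 1=U$ and to $U*U^\vee=\mathbf 1$. This shows that $\rho_{1,1}$ multiplies the trivial and quadratic characters in the usual way. Bi-exactness gives the remaining assertions. ∎

For admissible $\pi$, the type at $1$ gives
$$m(\pi):=\frac{\operatorname{sd}\pi}{\dim\pi}=1-\frac{2r_-}{r-b_+}.\tag{5}$$
In particular $m(U)=m(U^\vee)=-1$.

**Lemma 6.** *Let $K_0=K\cap G_0$. All the $\theta_\psi$ lie in one coset $\Omega$ of $K_0$. Give $\Omega$ its invariant probability measure.*

(a) *On $\Omega$, the character of any object is a linear combination of $1$ and the characters of its admissible summands.*

(b) *The constant $1$ and the characters of pairwise geometrically non-isomorphic admissible objects are orthonormal in $L^2(\Omega)$.*

(c) *There is $\sigma\in K_0$ such that, for $\pi,\pi'$ in any such family,*
$$\int_\Omega\operatorname{tr}_\pi(\sigma g)\,\overline{\operatorname{tr}_{\pi'}(g)}\,dg=\begin{cases}m(\pi)&\pi=\pi',\\0&\pi\ne\pi'.\end{cases}$$

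*Proof.* An irreducible representation of $G/G_0$ is an object $\zeta^{\deg}\otimes\mathbf 1$, and every $\theta_\psi$ acts on it by $\zeta$. So all $\theta_\psi$ have the same image in $G/G_0$, and this image generates a Zariski dense subgroup. This defines $\Omega$.

(a) Let $M$ be irreducible under $G$, and let $g\in\Omega$. Then $g$ permutes the $G_0$-isotypic components of $M$ transitively. If there is more than one component, then $\operatorname{tr}_M(g)=0$. If there is only one, then $\operatorname{End}_{G_0}(M)$ is a matrix algebra. The element $g$ acts on it by an automorphism, necessarily inner, that fixes only the scalars. So this algebra is $\mathbb C$, and $M$ is geometrically irreducible. Now apply Lemma 5.

(b) This is Schur orthogonality for $K_0$, which is a maximal compact subgroup of $G_0$.

(c) By Lemma 5, $\operatorname{sd}$ is a homomorphism on the representation ring of $G_0$. The complexification of this ring is the algebra $\mathbb C[G_0]^{G_0}$ of class functions. Since $G_0$ is reductive, the map $G_0\to\operatorname{Spec}\mathbb C[G_0]^{G_0}$ is surjective. So there is $\sigma\in G_0$, which we may take to be semisimple, with $\operatorname{tr}_M(\sigma)=\operatorname{sd}M$ for all $M$.

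The traces of $\sigma$ on $\operatorname{Sym}^jM$ are bounded by $\dim\operatorname{Sym}^jM$, so they grow at most polynomially in $j$. Their generating function $\det(1-z\sigma\mid M)^{-1}$ therefore has no pole in $|z|<1$. Applying this to $M$ and $M^\vee$ shows that all eigenvalues of $\sigma$ have modulus one. Hence $\sigma$ is conjugate to an element of $K_0$, and we replace it by that element. Schur orthogonality evaluates the integral as $\operatorname{tr}_\pi(\sigma)/\dim\pi$ or $0$. ∎

### 4.3 Orbits

Consider the pullbacks by the six Möbius maps permuting $\{0,1,\infty\}$, and the ordinary tensor products with $\mathcal L_{\chi(\lambda)}$ and $\mathcal L_{\chi(1-\lambda)}$. These generate a group $\mathfrak S$ of order $24$. It acts on the geometric isomorphism classes of admissible sheaves of rank at least two. On types, it permutes the three points and exchanges $+$ and $-$ at an even number of them.

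For such a sheaf and $z\in\{0,1,\infty\}$, use the type at $z$ to define
$$\Delta_z(\pi)=2\Big(\frac{r_-}{r-b_+}+\frac{r_+}{r-b_-}-1\Big).$$
The denominators are positive, because scalar monodromy at one point would make the geometric monodromy abelian. They are at most $r=r_++r_-$, so $\Delta_z(\pi)\ge0$. By (5),
$$m(\pi)+m(\pi\otimes\mathcal L_{\chi(1-\lambda)})=-\Delta_1(\pi).$$
Summing over the $\mathfrak S$-orbit $O$ of $\pi$ gives the key sign condition
$$w(O):=-\sum_{\pi'\in O}m(\pi')=\frac{|O|}{6}\big(\Delta_0(\pi)+\Delta_1(\pi)+\Delta_\infty(\pi)\big)\ \ge\ 0.\tag{6}$$

## 5. A quadratic inequality

For admissible $\pi$, put $\varphi(\pi)=c\,\mu(t_\pi)$. By Lemma 4(a),
$$\varphi(U)=c+o(1),\qquad\varphi(\pi^\vee)=\overline{\varphi(\pi)} .$$
Geometrically isomorphic admissible sheaves differ by a twist $\zeta^{\deg}$ with $|\zeta|=1$. Such a twist multiplies both $\varphi(\pi)$ and $\operatorname{tr}_\pi|_\Omega$ by $\zeta$. So, again by Lemma 4(a), $|\varphi|$ is constant up to $o(1)$ on each orbit of bounded rank.

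For a function $F$ on $\Omega$, define
$$\Lambda(F)=\frac1{p-1}\sum_{\psi\ne1,\chi}\nu(\psi)F(\theta_\psi).$$
By Lemma 4(c), $\Lambda$ is a positive functional. For $\pi$ of bounded rank,
$$\Lambda(1)=1+o(1),\qquad\Lambda(\operatorname{tr}_\pi)=\varphi(\pi)+o(1).\tag{7}$$
Indeed, over all $\psi$, the mean of $\nu$ is $1$ and the mean of $\nu T_\pi$ is $p^{-1/2}\big(t_\pi(1)+(n-3)\mu(t_\pi)\big)$. The two omitted characters contribute $O(n/p)$ by (F1).

**Proposition 7.** *Let $\pi_1,\dots,\pi_l$ be admissible sheaves of rank at least two, lying in distinct orbits $O_1,\dots,O_l$. Suppose that $l$ and the ranks are bounded independently of $p$. Then*
$$2c^2+\sum_{i=1}^lw(O_i)\,|\varphi(\pi_i)|^2\le1+o(1).$$

*Proof.* We use an energy increment argument. Fix $\varepsilon\in(0,1)$. Call a finite set of pairwise geometrically non-isomorphic admissible sheaves *closed* if, up to geometric isomorphism, it is stable under duality and consists of $U$, $U^\vee$ and whole orbits. For a closed set $\Sigma$, put
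$$f_\Sigma=1+\sum_{\pi\in\Sigma}\overline{\varphi(\pi)}\operatorname{tr}_\pi .$$
This is a real function on $\Omega$, in any of our categories containing $\Sigma$. It is bounded in absolute value by $1+\sum_{\pi\in\Sigma}(\operatorname{rank}\pi)^2$.

We construct closed sets $\Sigma_0\subseteq\Sigma_1\subseteq\cdots$ whose sizes and ranks are bounded independently of $p$. Let $\Sigma_0$ be a minimal closed set containing the $\pi_i$. Given $\Sigma_j$, choose a bound $R_j$ for $|f_{\Sigma_j}|$ that is independent of $p$. Choose a real polynomial $Q_j$ such that
$$0\le Q_j(t)-\max(-t,0)\le\varepsilon^2\qquad(|t|\le R_j).$$
Let $\Sigma_{j+1}\supseteq\Sigma_j$ be a minimal closed set representing all admissible summands of convolutions of at most $\deg Q_j$ members of $\Sigma_j$. The number of these summands is bounded by the Tannakian dimensions, and their ranks are bounded by (F4).

For each fixed $j$, (F1) and Lemma 4(b) give Bessel's inequality
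$$\sum_{\pi\in\Sigma_j}|\varphi(\pi)|^2\le c^2B+o(1)\le B$$
for large $p$. Hence there is $j\le B/\varepsilon^2$ with
$$\sum_{\pi\in\Sigma_{j+1}\setminus\Sigma_j}|\varphi(\pi)|^2\le\varepsilon^2 .$$

Work in the category generated by $\Sigma_{j+1}$. Write $f=f_{\Sigma_j}$, $f'=f_{\Sigma_{j+1}}$ and $f_-=\max(-f,0)$. By Lemma 6(b),
$$\|f\|_2\le\|f'\|_2\le\sqrt{1+B},\qquad\|f'-f\|_2\le\varepsilon.$$
By Lemma 6(a), $Q_j(f)$ is a linear combination of $1$ and the $\operatorname{tr}_\pi$ with $\pi\in\Sigma_{j+1}$. Its coefficients are bounded, by orthonormality. Thus (7) gives
$$0\le\Lambda(Q_j(f))=\int_\Omega f'\,Q_j(f)+o(1)\le-\|f_-\|_2^2+\varepsilon\|f_-\|_2+\varepsilon^2\sqrt{1+B}+o(1).$$
It follows that $\|f_-\|_2=O(\varepsilon)$ for large $p$, with an absolute implied constant.

Translation by $\sigma$ preserves the measure on $\Omega$. By Lemma 6(c),
$$1+\sum_{\pi\in\Sigma_j}m(\pi)|\varphi(\pi)|^2=\int_\Omega f(\sigma g)f(g)\,dg\ge-2\|f\|_2\|f_-\|_2\ge-O(\varepsilon).$$
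On the left, $U$ and $U^\vee$ contribute $-2c^2+o(1)$. An orbit $O$ with representative $\pi$ contributes $-w(O)|\varphi(\pi)|^2+o(1)$. By (6), we may discard all orbits other than the $O_i$. Let $p\to\infty$ and then $\varepsilon\to0$. ∎

## 6. The Legendre family and the proof of Theorem 1

### 6.1 Explicit objects

The function $L$ is the trace function of the normalized first cohomology of the Legendre family. This sheaf has rank two and is geometrically irreducible. Its local monodromy at each of $0,1,\infty$ is a single Jordan block, with eigenvalues $+1,+1,-1$ respectively.

Let $E$ and $E'$ be its twists with trace functions $\chi(1-\lambda)L(\lambda)$ and $\chi(\lambda(1-\lambda))L(\lambda)$. Both are admissible. By Lemma 4(a) and (d),
$$\varphi(E),\ \varphi(E')\ \ge\ c^2-o(1).\tag{8}$$
The invariants of $U$, $E$ and $E'$ are as follows.

| | $\dim$ | $\operatorname{sd}$ | $W_+$ | $W_-$ |
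|---|---|---|---|---|
| $U$ | $1$ | $-1$ | $T$ | $T^{-1}$ |
| $E$ | $2$ | $-2$ | $T^2+T^{-2}$ | $2$ |
| $E'$ | $2$ | $-2$ | $2$ | $T^2+T^{-2}$ |

**Lemma 8.** *The objects $E$ and $E'$ have trivial Tannakian determinant. The geometric group of $E\oplus E'$ is $\mathrm{SL}_2\times\mathrm{SL}_2$.*

*Proof.* The identity $L(1/\lambda)=\chi(\lambda)L(\lambda)$ shows that the trace function of $E$ is real and invariant under inversion. The same holds over every finite extension of $\mathbb F_p$. So $E\cong E^\vee$, and $E*E=\mathbf 1\oplus\operatorname{Ad}E$.

By (F4), $W_+(\operatorname{Ad}E)=T^4+1+T^{-4}$ and $W_-(\operatorname{Ad}E)=3$. Thus $\operatorname{Ad}E$ has a single Jordan block at $0$. By Schur's lemma it has no geometrically trivial summand, so it is geometrically irreducible. The one-dimensional summand $\det E$ of $E*E$ must therefore be $\mathbf 1$.

The convolution powers of $E$ have unbounded Jordan blocks, so the geometric group of $E$ is infinite. An infinite algebraic subgroup of $\mathrm{SL}_2$ with irreducible adjoint representation is $\mathrm{SL}_2$.

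The same argument applies to $E'$. Finally, $\operatorname{Ad}E$ and $\operatorname{Ad}E'$ have different eigenvalues at $0$, so they are not geometrically isomorphic. Goursat's lemma completes the proof. ∎

By Lemmas 5 and 8, the object
$$\pi_{hij}=U^{*h}*\operatorname{Sym}^iE*\operatorname{Sym}^jE'$$
is admissible whenever $(h,i,j)\neq(0,0,0)$. The symmetric powers here are Tannakian. Inversion followed by tensoring with $\mathcal L_{\chi(\lambda)}$ respects convolution, fixes $U$, and exchanges $E$ and $E'$. So $\pi_{hij}$ and $\pi_{hji}$ lie in the same orbit.

Put $[i]=T^{2i}+T^{2i-4}+\dots+T^{-2i}$. By (F4) and Lemma 5, the invariants of $\pi_{hij}$ are
$$\dim=(i+1)(j+1),\qquad\operatorname{sd}=(-1)^{h+i+j}\dim,$$
$$W_+=(j+1)\,T^h\,[i],\qquad W_-=(i+1)\,T^{-h}\,[j].$$
The polynomials $W_\pm$ give the types at $0$ and $\infty$, and hence the rank $r$. The type at $1$ is $(r,r-\dim;0,0)$ if $h+i+j$ is even. It is $(r-\dim,r-\dim;\dim,\bullet)$ if $h+i+j$ is odd, where $\bullet$ stands for a positive integer.

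We need the following nine objects. Here $\Delta=\Delta_0+\Delta_1+\Delta_\infty$.

| $hij$ | type at $0$ | type at $1$ | type at $\infty$ | $\Delta\ge$ | orbit size $\ge$ | $w\ge$ |
|---|---|---|---|---|---|---|
| 110 | (3,1;0,0) | (3,1;0,0) | (1,1;2,2) | 2 | 12 | 4 |
| 011 | (4,2;4,2) | (8,4;0,0) | (4,2;4,2) | 4/3 | 6 | 4/3 |
| 111 | (6,2;2,2) | (4,4;4,•) | (2,2;6,2) | 52/21 | 12 | 104/21 |
| 030 | (8,2;0,0) | (4,4;4,•) | (8,2;0,0) | 8/7 | 12 | 16/7 |
| 130 | (10,2;0,0) | (10,6;0,0) | (6,2;4,4) | 1 | 24 | 4 |
| 031 | (16,4;8,4) | (24,16;0,0) | (16,4;8,4) | 4/5 | 12 | 8/5 |
| 131 | (20,4;4,4) | (16,16;8,•) | (12,4;12,4) | 2 | 24 | 8 |
| 033 | (32,8;32,8) | (64,48;0,0) | (32,8;32,8) | 4/7 | 6 | 4/7 |
| 133 | (40,8;24,8) | (48,48;16,•) | (24,8;40,8) | 2 | 12 | 4 |

Each bound on an orbit size is $24$ divided by the order of the stabilizer in $\mathfrak S$ of the displayed triple of types. The last column follows from (6). The nine orbits are distinct: any two differ in rank, or in the number of points at which both eigenvalues occur.

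### 6.2 A linear inequality

Put $\alpha=19/27$ and $\beta=4/27$. The polynomial
$$q(t)=1-\alpha t+\beta(t^3-2t)=\frac{(2t-3)^2(t+3)}{27}$$
is nonnegative on $[-2,2]$. On $\mathrm{SU}(2)$, if $t$ is the trace, then $t^3-2t$ is the character of $\operatorname{Sym}^3$. Also $|\operatorname{tr}_U|=1$ on $K$. Therefore
$$\operatorname{Re}\Big[(1-\operatorname{tr}_U)\,q(\operatorname{tr}_E)\,q(\operatorname{tr}_{E'})\Big]\ge0\quad\text{on }\Omega .$$

Expand the product in the characters of the $\pi_{hij}$, with $h\in\{0,1\}$ and $i,j\in\{0,1,3\}$, and apply $\Lambda$. By (7) and (8), the terms $\mathbf 1,U,E,E'$ contribute at most $1-c-2\alpha c^2+o(1)$. Grouping the other terms by orbit gives
$$c+2\alpha c^2-1\le\sum\kappa_{hij}\,|\varphi(\pi_{hij})|+o(1).\tag{9}$$
The sum runs over the nine objects above, with the following coefficients.

| $hij$ | 110 | 011 | 111 | 030 | 130 | 031 | 131 | 033 | 133 |
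|---|---|---|---|---|---|---|---|---|---|
| $\kappa$ | $2\alpha$ | $\alpha^2$ | $\alpha^2$ | $2\beta$ | $2\beta$ | $2\alpha\beta$ | $2\alpha\beta$ | $\beta^2$ | $\beta^2$ |
| $\kappa^2/w\le$ | .496 | .184 | .050 | .039 | .022 | .028 | .006 | .001 | .001 |

Thus $\sum\kappa^2/w<0.83$. By (9), the Cauchy–Schwarz inequality and Proposition 7,
$$c+\tfrac{38}{27}c^2-1\le\sqrt{0.83\,(1-2c^2)}+o(1).$$
At $c=0.67$, the left side exceeds $0.301$, while the square root is less than $0.292$. This contradiction proves Theorem 1. ∎
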